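\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\def\A{\mathbb A}\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\GL{{\rm GL}}\def\SO{{\rm SO}}\def\Ind{{\rm Ind}}\def\aInd{{}^{\rm a}{\rm Ind}}
\def\ab{|\cdot|}\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cY{\mathcal Y}
\def\cG{\mathcal G}\def\bH{\mathbf H}\def\g{\mathfrak g}\def\supp{{\rm supp}}

\title[Eisenstein classes and ratios of $L$-values]{Pairs of Eisenstein classes and ratios of critical values of Rankin--Selberg $L$-functions in all ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67; 11F66, 11F70, 11F75}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

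\section{\bf Introduction}

This article determines ratios of critical values of Rankin--Selberg $L$-functions for $\GL_n\times\GL_{n'}$ over a totally real field $F$, for all $n$ and $n'$. Harder and Raghuram \cite{HR,HR2} proved a rationality theorem for the ratio of two successive critical values when $nn'$ is even. When $nn'$ is odd, the critical points on each side of the centre proceed in steps of two. Bhagwat and Raghuram \cite[Appendix 2]{HR} showed that rank-one Eisenstein cohomology then misses even the one possible pair of successive points. We remove the parity condition, and we also compare the values of different twists. The idea is to pair an Eisenstein class of $\GL_M$ with an Eisenstein class of $\GL_{M-1}$, for a very large $M$.

Let $d$ and $D_F$ be the degree and the discriminant of $F$. Let $\sigma,\sigma'$ be cohomological cuspidal representations of $\GL_n$ and $\GL_{n'}$, normalized so that critical points are integers. All $L$-functions are taken without their archimedean factors. We write $Q\sim Q'$ when $Q/Q'$ is algebraic and Galois equivariant. Put $e(m)=nn'/2$ if $nn'$ is even. If $nn'$ is odd, put $e(m)=(nn'+1)/2$ to the right of the centre and $e(m)=(nn'-1)/2$ to the left.

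Let $\chi$ be a character of finite order, with Gauss sum $\cG(\chi)$ and with sign $(-1)^{m'-m}$ at every real place. Thm.\,\ref{thm:main} says that
\begin{equation}\label{eq:intro1}
\frac{L(m',\sigma\times\sigma'\otimes\chi)}{L(m,\sigma\times\sigma')}\ \sim\ \bigl((2\pi i)^{d(m'-m)}\,\cG(\chi)\bigr)^{e(m)}
\end{equation}
whenever both values are critical and the denominator is nonzero. If $n$ and $n'$ are odd, and $m<m'$ are critical points on opposite sides of the centre, it says that
\begin{equation}\label{eq:intro2}
\frac{L(m',\sigma\times\sigma')}{L(m,\sigma\times\sigma')}\ \sim\ (2\pi i)^{d(m'e(m')-me(m))}\sqrt{D_F}\ \Omega(\sigma)\,\Omega(\sigma'),
\end{equation}
where the relative period $\Omega(\sigma)$ depends on $\sigma$ alone. Formula \eqref{eq:intro1} is the period relation that Deligne's conjecture \cite{De} predicts; see Blasius \cite{Bl}. A factorization of the shape \eqref{eq:intro2} was predicted by the motivic calculation of \cite{BR}.

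The weights need not be regular, and the central value may vanish or be the only critical value. One configuration is left open. Call $(\sigma,\sigma')$ {\it exceptional} if $n$ and $n'$ are odd and each of the two representations has a cuspidal parameter equal to $2$ at some real place. We do not prove the formulas for such pairs. An exceptional pair has no critical point if $F=\Q$, and in general only the two integers adjacent to the centre can be critical for it. Hence there is no exception over $\Q$, and there is none over any $F$ for \eqref{eq:intro1} with $\chi=1$.

\medskip

Let us place this among the results that followed \cite{HR}. Raghuram \cite{Ra} treated successive values over totally imaginary fields. For $n'=n-1$ and interlacing weights, \eqref{eq:intro1} is due to Li, Liu and Sun \cite{LLS}. Other pairs of ranks were studied, under conditions on the weights, by Mahnkopf \cite{Ma}, Jin--Yan \cite{JY} and Rai--Sachdeva \cite{RS}; the last of these concerns odd $n$ and $n'=1$. Our theorem includes the Galois invariance of the vanishing of a central critical value, of which cases are found in \cite{HR2} and Clozel--Kret \cite{CK}.

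The work closest to ours is Chen's \cite{Ch}. Over $\Q$, for $nn'$ even and sufficiently regular weights, he proved that cross ratios of critical values are algebraic. He did so by pairing the Eisenstein class of an isobaric sum with an auxiliary cuspidal class, developing a method of \cite{Ma} and Grobner--Lin \cite{GL}. We take from him the use of cross ratios, and the device of evaluating unknown constants on sums of representations of $\GL_1$ and $\GL_2$.

\medskip

In \S\,\ref{sec:prelim} we encode archimedean components by diagrams of segments. In \S\,\ref{sec:eis} we describe bottom-degree Eisenstein cohomology, allowing two inducing representations of odd rank. Two further ingredients are then needed. The first is that the Rankin--Selberg pairing is rational when {\it both} classes are Eisenstein (\S\,\ref{sec:pair}). This lets us put $\sigma$ into one class and $\sigma'$ into the other, and fill the gaps between their weights with auxiliary representations. A narrow gap forces an auxiliary $L$-value to be central, so the second ingredient is a nonvanishing theorem for central values (\S\,\ref{sec:nv}). A combinatorial lemma assembles these into relations among $L$-values (\S\,\ref{sec:comb}), from which the main theorem is deduced in \S\,\ref{sec:L}.

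To summarize, we prove:
\begin{itemize}
\item The period relations for critical values in all ranks, Thm.\,\ref{thm:main}.
\item The rationality of the pairing of two Eisenstein classes, Thm.\,\ref{thm:pair}.
\item The existence of cohomological twists with nonzero central value, Thm.\,\ref{thm:nv}.
\end{itemize}

\section{\bf Cohomological representations and their diagrams}\label{sec:prelim}

\subsection{Pieces and families}
Let $\A$ be the ad\`ele ring of $F$, with its standard character $\psi$. A {\it piece} of rank $n$ is a cuspidal representation $\sigma$ of $\GL_n(\A)$ such that $\sigma^\natural=\sigma|\det|^{(n-1)/2}$ is cohomological. By \cite{Cl} it has a {\it weight} $w=w(\sigma)\in\Z$ with the following property. At a real place $v$, the parameter of $\sigma_v$ is a sum of representations $\Ind(z^a\bar z^b)$, with integers $a>b$ and $a+b=w$, together with a character $x^{w/2}{\rm sgn}^{e_v}$ if $n$ is odd.

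We draw these as {\it segments} $[b,a]$ and a {\it point} $w/2$ of {\it signature} $e=(e_v)$, $e_v\in\Z/2$. Endpoints and points are called {\it vertices}; there are $n$ distinct ones at each $v$. The lengths $a-b$ are the positive cuspidal parameters of \cite{HR}. A {\it row} is a choice of one segment at each $v$, with $a+b$ independent of $v$. Ordered by length, the segments of $\sigma$ form $\lfloor n/2\rfloor$ rows.

A {\it family} is a finite multiset of pieces. Its {\it type} is the sum of their archimedean parameters. Its rank, diagram and $L$-functions are those of the isobaric sum. It is {\it pure} if its pieces have the same weight and its vertices at each $v$ are distinct. For two families put
$$\lambda(X,Y)=L(0,X\times Y^\vee).$$

\subsection{Galois conjugation}
For $\alpha\in{\rm Aut}(\C)$ there is a piece ${}^\alpha\sigma$ with $({}^\alpha\sigma)^\natural_f={}^\alpha(\sigma^\natural_f)$ \cite{Cl}. Its segments are those of $\sigma$ with the places permuted. Its signature is that of $\sigma$, as the central character shows.

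If a number $Q$ is attached to some pieces, let $Q^\alpha$ be the number attached to their conjugates, and put $[Q]=\alpha(Q)/Q^\alpha$. By definition $Q\sim Q'$ means that $Q'^\alpha\ne0$ and $\alpha(Q/Q')=Q^\alpha/Q'^\alpha$ for all $\alpha$. Then $Q/Q'$ lies in the rationality field of the pieces. In proofs $\alpha$ is fixed, and all constants may depend on it.

Let $\kappa\in\widehat\Z^\times$ be the value at $\alpha$ of the cyclotomic character. Gauss sums are normalized so that $[\cG(\chi)]=\alpha(\chi(\kappa))$. For a piece $\eta=\chi\ab^j$ of rank one, with $\chi$ of finite order, put $\delta(\eta)=(2\pi i)^{dj}\cG(\chi)$. The signature of $\eta$ is trivial when $\chi_v={\rm sgn}^j$ for all $v$.

\subsection{Critical pairs}\label{sec:crit}
For a pair $(X,Y)$ of families, draw $X$ in black, and draw $Y$ in white after a shift by $+\frac12$. Thus black vertices lie in $\Z$ and white vertices in $\frac12+\Z$. The pair is {\it nested} if the following hold at every $v$:
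\begin{itemize}
\item the vertices are distinct, the segments are totally ordered by inclusion, and every segment contains every point;
\item a black point $x$ and a white point $y$ have the same $e_v$ if $x>y$, and opposite $e_v$ if $x<y$.
\end{itemize}
The $\Gamma$-factors show that $s=0$ is critical for $\Ind(z^p\bar z^q)$ when exactly one of $p,q$ is positive. It is critical for $x^p{\rm sgn}^e$ when $p>0$, $e=0$, or $p\le0$, $e=1$. So for pure $X$ and $Y$, the value $\lambda(X,Y)$ is critical if and only if $(X,Y)$ is nested.

For a pure nested pair put $k=w(X)-w(Y)$. The value is central when $k=1$. If $k\neq1$ it is nonzero, by the functional equation and the nonvanishing of unitary Rankin--Selberg $L$-functions on $\Re(s)\ge1$ \cite{Sh}.

The pair is {\it exceptional} if both ranks are odd and each of $X,Y$ has a segment of length $2$ at some place. Nestedness then forces $k\in\{0,2\}$. It also forces the two places to be different, since segments of equal length cannot be nested.

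We use two symmetries. The {\it swap} $\lambda(X,Y)=\lambda(Y^\vee,X^\vee)$ reflects the diagram and exchanges the colours. The functional equation replaces $k$ by $2-k$, and for $k\ne1$ it gives
\begin{equation}\label{eq:fe}
[\lambda(X,Y)]=c\cdot\alpha\bigl(\omega_X^{n'}\omega_Y^{-n}(\kappa)\bigr)\,[\lambda(X^\vee,Y^\vee\ab^{-1})].
\end{equation}
Here $n,n'$ are the ranks, $\omega_X,\omega_Y$ are the central characters, and $c$ depends only on the types. This follows from the behaviour of local constants under $\alpha$; see \cite[\S5]{De} and \cite{He}.

\subsection{Auxiliary families}\label{sec:fresh}
Fix a nonempty finite set $S$ of finite places, and two distinct CM quadratic extensions $K,K'$ of $F$ in which $S$ splits. Every family considered will be, at each $u\in S$, a subquotient of a principal series. Write $\supp_u$ for its multiset of inducing characters. Call $(X,Y)$ {\it separated} if, for each piece $\sigma$ of $X$ and each $j\in\Z$, there is $u\in S$ with $\supp_u(\sigma\ab^j)\not\subset\supp_u(Y)$.

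Auxiliary families are chosen one after another, and are always taken {\it fresh}. This means that, for $u\in S$, their inducing characters have larger conductors than all those met before. A fresh family is separated from earlier ones, in either order. Adding it to one member of a separated pair gives a separated pair.

Every pure type is the type of a fresh {\it reference family}. This consists of one piece of rank two for each row, induced from a Hecke character of $K$ (or of $K'$, as specified), and of a Hecke character of $F$ if the rank is odd.

\subsection{Known results on $L$-values}\label{sec:known}
We use the following.
\begin{enumerate}
\item[(K1)] (Harder--Raghuram \cite[Thm.\,7.21]{HR2}.) Let $X,Y$ be pure of even ranks $n,n'$. If $s=0$ and $s=1$ are critical and $L(1,X\times Y^\vee)\ne0$, then $L(0,X\times Y^\vee)\sim(2\pi i)^{-dnn'/2}L(1,X\times Y^\vee)$.
\item[(K2)] Formula \eqref{eq:intro1} holds over any totally real field for ranks $(1,1)$, by Siegel and Klingen. It holds for ranks $(2,1)$ by Shimura \cite[Thm.\,4.3]{Shi}; see also \cite{Ro,LLS}.
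\item[(K3)] (Rohrlich \cite{Ro}.) A cuspidal representation of $\GL_2$ over a number field has a twist with nonzero central value, by a character of finite order which is trivial at infinity and unramified at finitely many given places.
\end{enumerate}

\section{\bf Eisenstein cohomology in the bottom degree}\label{sec:eis}

\subsection{The classes}
Call a family $\Pi$ {\it admissible} if $(\Pi,\emptyset)$ is nested, no piece is a twist of another by a power of $\ab$, and there are at most two points. If there are two points, we require their signatures to be opposite at every place.

Order the pieces $\sigma_1,\dots,\sigma_r$ by nonincreasing weight. Let $n_i$ be their ranks, $M=\sum n_i$, $m_i=\sum_{j>i}n_j$, and $G=\GL_M$. With $\times$ denoting normalized and $\aInd$ unnormalized induction, put
$$\Pi^\natural=(\sigma_1\times\dots\times\sigma_r)|\det|^{(M-1)/2}=\aInd_P^G\bigl(\textstyle\bigotimes_i\sigma_i^\natural\ab^{m_i}\bigr).$$
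Let $V$ be the algebraic representation whose dual has the infinitesimal character of $\Pi^\natural_\infty$. Let $K_\infty=\SO(M)^d\,\R_{>0}$, and let $\cS^G$ be the tower of spaces $G(F)\backslash G(\A)/K_\infty K_f$. Put $q=d\lfloor M^2/4\rfloor$. Denote by $\bH(\Pi)$ the generalized eigenspace in $H^q(\cS^G,V)$ for the Hecke eigenvalues of $\Pi^\natural$ at almost all places. For families with at most one point, compare the next proposition with \cite{Ch,JLS2}.

\begin{prop}\label{prop:eis}
Let $\Pi$ be admissible.
\begin{enumerate}
\item Eisenstein series embed $\Pi^\natural$ in the space of automorphic forms, and induce an isomorphism $H^q(\g,K_\infty;\Pi_\infty^\natural\otimes V)\otimes\Pi_f^\natural\simeq\bH(\Pi)$.
\item If $\Pi$ has no point, $H^q(\g,K_\infty;\Pi_\infty^\natural\otimes V)$ contains each character of $\pi_0(G(F\otimes\R))$ once. Otherwise it is a line with character $(-1)^e$, where $e$ is the signature of the lowest point.
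\item $\Pi_\infty^\natural$ contains an irreducible generic submodule $J$, and $H^q(\g,K_\infty;J\otimes V)$ maps onto $H^q(\g,K_\infty;\Pi_\infty^\natural\otimes V)$.
\end{enumerate}
\end{prop}

\begin{proof}
The normalized local intertwining operators are holomorphic in the closed positive chamber \cite[I.10]{MW1}. Up to $\varepsilon$-factors, the normalizing factors are products of quotients $\Lambda(s,\sigma_i\times\sigma_j^\vee)/\Lambda(s+1,\sigma_i\times\sigma_j^\vee)$ of completed $L$-functions, with $i<j$. The numerators are entire and the denominators are nonzero at $s=0$. So the Eisenstein series is holomorphic at our point. The component of its constant term along $P$ that belongs to $\bigotimes\sigma_i$ is the section itself, which gives the embedding.

By \cite{Fr}, \cite[Thm.\,1.4]{FS} and \cite[II, Thm.\,4.4]{JS}, the space $\bH(\Pi)$ is the cohomology of the span of the Taylor coefficients of these series. The same constant term identifies that span with $\aInd_P^G(\bigotimes\sigma_i^\natural\ab^{m_i}\otimes{\rm Sym}\,\mathfrak a^*)$, where $\mathfrak a=\mathfrak a_P/\mathfrak a_G$.

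Delorme's lemma \cite[III.3.3]{BW} writes the cohomology of $\Pi^\natural_\infty$ as $C^\bullet\otimes\Lambda^\bullet\mathfrak a^*$. Here $C^\bullet$ is the part of the cohomology of the inducing data where all blocks have the same sign (cf.\ \cite[\S4.2]{HR}), shifted by the length of a Kostant representative. Inserting ${\rm Sym}\,\mathfrak a^*$ projects onto $C^\bullet\otimes\Lambda^0$, which is an isomorphism in the lowest degree.

At each place, the length of the Kostant representative counts the pairs of vertices $x>y$ with $x$ in an earlier piece than $y$. By nestedness two pieces contribute $n_in_j/2$, or $(n_in_j+1)/2$ if both ranks are odd. Adding $\sum\lfloor n_i^2/4\rfloor$ gives $\lfloor M^2/4\rfloor$. So the lowest degree is $q$, and (1) follows. In its lowest degree a block of even rank carries every sign once, and a block of odd rank carries the sign $(-1)^{e+m_i}$. This gives (2).

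By Speh's criterion \cite[Thm.\,10b]{Mo}, induction from nested segments and at most one point inside them is irreducible. This settles (3) unless there are two points. In that case the criterion lets us move the two characters past the discrete series factors. They then induce a principal series of $\GL_2(\R)$ which has a discrete series submodule with finite-dimensional quotient. Replacing the principal series by this submodule gives $J$. The quotient has no $(\mathfrak{sl}_2,\SO(2))$-cohomology in degree one, so surjectivity follows from the functoriality of Delorme's lemma.
\end{proof}

\subsection{Whittaker functionals}
Call a character $\varepsilon$ {\it allowed} for $\Pi$ if it occurs in (2). For each type and each allowed $\varepsilon$, fix a model of $J$, a Whittaker functional $W_\infty$ on it, and a generator of $H^q(\g,K_\infty;J\otimes V)(\varepsilon)$. An embedding $J\subset\Pi^\natural_\infty$ then identifies $\bH(\Pi)(\varepsilon)$ with $\Pi_f^\natural$.

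The global Whittaker coefficient on $J\otimes\Pi_f^\natural$ has the form $W_\infty\otimes W_\Pi$. It is the product of the local Jacquet integrals at finitely many places, divided by the remaining part of $\prod_{i<j}L(1,\sigma_i\times\sigma_j^\vee)$ \cite[Ch.\,7]{Sh}. So $W_\Pi\neq0$. As a functional on $\bH(\Pi)(\varepsilon)$ it does not depend on the embedding of $J$.

Now $\alpha$ maps $\bH(\Pi)(\varepsilon)$ onto $\bH({}^\alpha\Pi)(\varepsilon)$. Put $a={\rm diag}(\kappa^{M-1},\dots,\kappa,1)$. By uniqueness of Whittaker functionals there is $t(\Pi,\varepsilon)\in\C^\times$ with
\begin{equation}\label{eq:t}
\alpha\bigl(W_\Pi(a^{-1}\xi)\bigr)=t(\Pi,\varepsilon)\,W_{{}^\alpha\Pi}(\alpha\xi),\qquad\xi\in\bH(\Pi)(\varepsilon).
\end{equation}
The following is the period relation for isobaric sums of \cite{GL,Ch}, in the form we need.

\begin{lemma}\label{lem:t}
Write $\Pi=X_1\sqcup\dots\sqcup X_l$ with pure families $X_i$ of nonincreasing weights. Then
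$$t(\Pi,\varepsilon)=c\prod_it_i\prod_{i<j}[L(1,X_i\times X_j^\vee)]^{-1}.$$
Here $c$ depends only on $\varepsilon$ and the types of the $X_i$. The factor $t_i$ depends only on $\varepsilon$, $X_i$, $M$ and the total rank $m_i$ of the later blocks.
\end{lemma}

\begin{proof}
Let $P'$ be the parabolic subgroup defined by the blocks. Restrict to its boundary stratum, and project to the Hecke eigenvalues of $\bigotimes X_i^\natural\ab^{m_i}$. By Kostant's theorem, the K\"unneth formula and the count of degrees above, we get a map
$$\bH(\Pi)(\varepsilon)\longrightarrow\aInd_{P'}^G\ \textstyle\bigotimes_i\bH(X_i\ab^{m_i})(\varepsilon).$$
It commutes with $\alpha$ up to a scalar. This scalar comes from identifying the Kostant summands, so it depends only on the types. Form the Eisenstein series in stages. Then the map sends the class of a section $\phi$ to $\phi$, again up to an archimedean constant.

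Take $\phi$ spherical outside a large finite set $S'$, and compactly supported modulo $P'$ in the big cell at $S'$. Up to a constant depending on the types and the measures, $W_\Pi(\phi)$ is the Jacquet integral over $S'$ of $(\bigotimes W_{X_i\ab^{m_i}})\circ\phi$, divided by $\prod_{i<j}L^{S'}(1,X_i\times X_j^\vee)$. This integral is a finite sum, so we may apply $\alpha$ term by term.

Moving $a^{-1}$ to the left turns it, in the $i$-th block, into the analogous element for that block times the scalar $\kappa^{-p_i}$, where $p_i$ is the total rank of the earlier blocks. So that block contributes $t(X_i\ab^{m_i},\varepsilon)\,\alpha(\omega_{X_i}(\kappa))^{-p_i}$. Finally, the Euler factors at $S'$ are finite at $s=1$ and are $\sim1$.
\end{proof}

\section{\bf The pairing of two Eisenstein classes}\label{sec:pair}

A nested pair is {\it centred} if it has exactly one point, or three points of alternating colours. It is {\it balanced} if moreover, at each $v$, the colours of all the vertices alternate, beginning and ending with black. The ranks are then $M$ and $M-1$.

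\begin{thm}\label{thm:pair}
Let $(\Pi,\Sigma)$ be a balanced and separated pair of admissible families. Then
$$\alpha\bigl(\lambda(\Pi,\Sigma)\bigr)=c\cdot t(\Pi,\varepsilon)\,t'(\Sigma,\varepsilon)\,\lambda(\Pi,\Sigma)^\alpha .$$
Here the allowed sign $\varepsilon$ is determined by $M$ and the signatures of the points. The constant $c\neq0$ depends only on the types, and $t'(\Sigma,\varepsilon)\ne0$ depends only on $\Sigma$ and $\varepsilon$.
\end{thm}

The proof occupies this section.

\subsection{The archimedean pairing}
Let $H=\GL_{M-1}\subset G$ and $\Sigma^*=\Sigma^\vee\ab^{1-M}$, so that $\lambda(\Pi,\Sigma)=L(\frac12,\Pi^\natural\times\Sigma^{*\natural})$. Let $V',J',q'$ be attached to $\Sigma^*$ as in \S\,\ref{sec:eis}. The alternation of colours is the branching condition for a nonzero $H$-invariant form on $V\otimes V'$. The space $\cY=H(F)\backslash H(\A)/\SO(M-1)^d(K_f\cap H)$ has dimension $q+q'$, and its orientation character is $(-1)^M$ at each place.

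There are unique allowed signs $\varepsilon,\varepsilon'$ for $\Pi,\Sigma^*$ with $\varepsilon\varepsilon'=(-1)^M$. With one point this is clear. With three points, it amounts to the fact that the lowest black point and the highest white point have opposite signatures.

We use the following theorem of Jin, Liu and Sun \cite[Thm.\,1.6(b)]{JLS1}, which extends Sun's theorem for tempered representations. For irreducible generic cohomological $J,J'$ whose coefficients admit an invariant form, the normalized Rankin--Selberg integral at $\frac12$ pairs the bottom-degree classes of signs $\varepsilon,\varepsilon'$ nontrivially. The normalizing $\Gamma$-factor is finite here, because the vertices interlace.

\subsection{A partial compactification}
Fix a neat level $K^S$ outside $S$, and let the level $K_S$ at $S$ shrink. Let $\theta={\rm diag}(1,\dots,1,-1)$. Let $\cX$ be the open subset of the Borel--Serre compactification of $\cS^G$ obtained by adding only the strata represented by pairs $(Q,g)$ with
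\begin{equation}\label{eq:strata}
\theta\in Q(F),\qquad g\in H(F_S)\,G(\A_f^S).
\end{equation}

Consider a Siegel set of $H$, with the centre included. It is covered by $M$ Siegel sets of $G$, according to the position of $1$ among the diagonal entries. Their Borel subgroups contain $\theta$. So the image of the proper map $\cY\to\cS^G$ is relatively compact in $\cX$. Pull-back therefore maps $H^q(\cX,\partial\cX;V)$ to $H^q_c(\cY,V)$.

From now on the cohomology groups are direct limits over $K_S$. They carry an action of $H(F_S)$ and of the Hecke operators of $G$ outside $S$. Cup product, normalized by a rational Haar measure on $H(\A_f)$, gives a pairing
$$\langle\ ,\ \rangle:H^q(\cX,\partial\cX;V)\times\bH(\Sigma^*)\longrightarrow\C .$$
It is $H(F_S)$-invariant. It commutes with $\alpha$ if the forms on $V\otimes V'$ are chosen compatibly.

\subsection{An operator that kills the boundary}
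The cohomology of $\partial\cX$ is the abutment of a spectral sequence built from the cohomology of the strata \eqref{eq:strata}. All the strata of a given conjugacy class of $Q$ together contribute a representation induced from the cohomology of the Levi quotient $M_Q$ \cite[\S4.2]{HR}. Keeping only those in \eqref{eq:strata}, and shrinking $K_S$, restricts its sections to finitely many closed $H(F_S)$-orbits on the flag variety.

Hence the generalized $\Pi$-eigenspace $H^\bullet(\partial\cX,V)_\Pi$ has a finite filtration by subquotients of sums of representations
\begin{equation}\label{eq:ind}
\aInd_{(Q\cap H)(F_S)}^{H(F_S)}W,\qquad\theta\in Q(F),\quad Q\neq G .
\end{equation}
Here $W$ is a union of representations of $M_Q(F_S)$ of finite length. Apply \cite{Fr,FS} to $M_Q$, together with \cite[II, Thm.\,4.4]{JS}. This shows that the supercuspidal supports of $W$ are obtained by distributing the pieces of $\Pi$ among the blocks of $M_Q$, and twisting by $\delta_Q^{1/2}|\det|^{(M-1)/2}$.

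All blocks of $M_Q$ but one lie in $H$, and on them $\delta_Q^{1/2}\delta_{Q\cap H}^{-1/2}=|\det|^{\pm1/2}$. So every constituent of \eqref{eq:ind} has, at all $u\in S$, a support containing $\supp_u(\sigma_i\ab^{M/2-j})$, for some $i$ and some $j\in\{0,1\}$.

For given $i,j$ this condition defines a closed subset of the Bernstein variety of $H(F_S)$. Since $(\Pi,\Sigma)$ is separated, none of these subsets contains the support of $\Sigma\ab^{M/2}$, which is that of the dual of $\Sigma^{*\natural}$. Choose an element $T$ of the Bernstein centre which vanishes on all these subsets and equals $1$ at that point. Then
\begin{equation}\label{eq:T}
\langle Tx,y\rangle=\langle x,y\rangle,\qquad T\ \text{is locally nilpotent on \eqref{eq:ind} and on}\ H^\bullet(\partial\cX,V)_\Pi .
\end{equation}
The conjugate ${}^\alpha T$ has the same properties for $({}^\alpha\Pi,{}^\alpha\Sigma)$. Operators that annihilate unwanted Eisenstein contributions are used in a similar spirit in \cite{LV}.

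\subsection{Lifting the Eisenstein classes}
Let $\xi_0\in\Pi_f^\natural$ be fixed by $K^S$, and let $\xi=T^l\xi_0$ with $l$ large. Let $\omega_\xi$ be the corresponding closed Eisenstein form of sign $\varepsilon$. The constant term along $Q$, restricted to $H(F_S)$, takes values in a representation \eqref{eq:ind}. So all constant terms of $\omega_\xi$ vanish along the strata \eqref{eq:strata}, once $K_S$ fixes $\xi$.

By \cite[I.2.10]{MW2}, the form $\omega_\xi$ and its derivatives then decrease rapidly towards $\partial\cX$. In other words $\omega_\xi$ is a smooth form on $\cX$ vanishing to infinite order on $\partial\cX$. Such forms give a fine resolution of the extension of $V$ by zero. So $\omega_\xi$ defines a class $x_\xi\in H^q(\cX,\partial\cX;V)$ lifting $\xi$. The construction commutes with the Hecke operators outside $S$, so $x_\xi$ lies in the $\Pi$-eigenspace.

The same applies to $\alpha\xi=({}^\alpha T)^l\alpha\xi_0$. Both $\alpha x_\xi$ and $x_{\alpha\xi}$ lift $\alpha\xi$. Their difference therefore comes from the ${}^\alpha\Pi$-eigenspace in the cohomology of $\partial\cX$. By \eqref{eq:T} it pairs to zero with $\bH({}^\alpha\Sigma^*)$. Thus
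\begin{equation}\label{eq:rat}
\alpha\langle x_\xi,\xi'\rangle=\langle x_{\alpha\xi},\alpha\xi'\rangle,\qquad\xi'\in\bH(\Sigma^*)(\varepsilon').
\end{equation}

\subsection{Evaluation of the pairing}
Write $\omega_\xi=\omega_0+d\beta$, where $\omega_0$ vanishes near $\partial\cX$ and $\beta$ vanishes to infinite order on $\partial\cX$. The form $\omega_{\xi'}$ has moderate growth, so Stokes' theorem gives $\langle x_\xi,\xi'\rangle=\int_\cY\omega_\xi\wedge\omega_{\xi'}$. This is a sum of values at $s=0$ of entire functions
$$\int_{H(F)\backslash H(\A)}\varphi(h)\varphi'(h)|\det h|^s\,dh .$$
The constant terms of $\varphi$ along the standard maximal parabolic subgroups vanish on the mirabolic subgroup. So $\varphi$ has there the same Whittaker expansion as a cusp form, and the integral unfolds for $\Re(s)\gg0$ as in \cite[\S6]{CP}. We obtain
\begin{equation}\label{eq:unfold}
\langle x_\xi,\xi'\rangle=c_\infty\,\lambda(\Pi,\Sigma)\,Z(\xi,\xi').
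\end{equation}
Here $c_\infty\neq0$ is the archimedean pairing. The factor $Z$ is the product over the finite places of the local integrals, formed with $W_\Pi$ and $W_{\Sigma^*}$ (the latter for $\psi^{-1}$), each divided by its $L$-factor.

The local components of $\Pi^\natural$ and $\Sigma^{*\natural}$ are standard modules. Indeed, the exponents of a unitary generic representation lie in $(-\frac12,\frac12)$. So two square-integrable factors that are out of order have exponents differing by less than $1$, and they commute. By \cite[\S9]{JPS}, the form $Z$ is therefore finite and not identically zero. Moreover $Z(\xi,\xi')=Z(\xi_0,\xi')$, so we may assume this number is nonzero.

Each local integral is a Laurent series whose coefficients are finite sums. Substituting $h\mapsto a^{-1}h$ and using \eqref{eq:t} gives
$$\alpha\bigl(Z(\xi,\xi')\bigr)=t(\Pi,\varepsilon)\,t(\Sigma^*,\varepsilon')\,\alpha(\omega_\Sigma(\kappa))\,Z(\alpha\xi,\alpha\xi').$$
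Together with \eqref{eq:rat} and \eqref{eq:unfold}, this proves Thm.\,\ref{thm:pair}. \qed

\section{\bf Nonvanishing of central values}\label{sec:nv}

\begin{thm}\label{thm:nv}
For each $N\geq2$ there is $R=R(N,F)$ with the following property. Let $\mathcal P$ be a finite set of pieces of total rank at most $N$. Consider a pure type of one of two kinds:
\begin{enumerate}
\item $2N-1$ rows, whose lengths at each $v$ differ pairwise by at least $R$;
\item a point and $N$ rows, whose lengths at each $v$ are at least $R$ and differ pairwise by at least $R$.
\end{enumerate}
Then there is a fresh family $\tau$ of this type such that $L(s,\sigma\times\tau^\vee)$ is nonzero at its centre for every $\sigma\in\mathcal P$.
\end{thm}

Note that in (1) the innermost row is arbitrary. The proof is a globalization by Poincar\'e series, in the manner of Harris--Li \cite{HL} and Prasad--Schulze-Pillot \cite{PS}. We apply it to the Rankin--Selberg integrals of Ginzburg, Rallis and Soudry \cite{GRS}.

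\subsection{The groups}
In case (1) let $K_0=K$ and $\tilde G={\rm U}(N,N)$. Let $G={\rm U}(2N-1)$ be the stabilizer of an anisotropic vector, and let $\omega$ and $\vartheta$ be trivial. In case (2) let $K_0=F$ and $G={\rm Sp}_{2N}$. Let $\tilde G$ be the metaplectic cover, $\omega$ the Weil representation, and $\vartheta$ a theta series in $\omega$.

Choose distinct unitary cuspidal representations $\rho_1,\dots,\rho_r$ over $K_0$, of total rank $N$. They are to include all constituents of the base changes to $K_0$ of the unitary twists $\sigma\ab^{-w(\sigma)/2}$, for $\sigma\in\mathcal P$.

Let $w$ be the weight of the given type. Choose a unitary Hecke character $\mu$ of $K_0$ as follows. In case (1) it has type $(z/\bar z)^{w/2}$ at infinity. In case (2) it has finite order and $\mu_v={\rm sgn}^{N+w/2+e_v}$. Above $S$ it is so ramified that it is fresh, and that the $\rho_i\mu^{-1}$ and their conjugate duals are $2r$ distinct representations.

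Put $\rho=(\rho_1\times\dots\times\rho_r)\mu^{-1}$. Let $I$ be the representation of $\tilde G(\A)$ unitarily induced from $\rho$ on the Siegel parabolic subgroup; in case (2) we include the Weil index that cancels the one in $\omega$. The Eisenstein series $E$ attached to $I$ lie on the unitary axis, so they are holomorphic. They have unitary exponents, so $\vartheta E=O(\|g\|^A)$ with $A$ depending only on $N$ and $F$ \cite[I.4.1]{MW2}.

\subsection{A local lemma}
\begin{lemma}\label{lem:gg}
At each place $u$, the unitary representation $\omega_u\otimes I_u$ of $G(F_u)$ is isomorphic to $L^2(U\backslash G(F_u),\psi_U)$, for a maximal unipotent subgroup $U$ and a nondegenerate character $\psi_U$.
\end{lemma}

\begin{proof}
The restriction of the unitary generic representation $\rho_u$ to the mirabolic subgroup $P_N$ is unitarily induced from a nondegenerate character of its maximal unipotent subgroup \cite[I]{JS}.

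In case (1), $G$ has an orbit of full measure on the Lagrangian subspaces. The stabilizer is the semidirect product of $\GL_{N-1}$ with the unipotent radical of the corresponding parabolic subgroup of $G$. It acts on the Lagrangian through a surjection onto $P_N$.

In case (2), $\omega_u\otimes I_u$ is induced from the representation $L^2(F_u^N)\otimes\rho_u$ of the Siegel parabolic subgroup. The first factor is induced from the character $x\mapsto\psi(x_{NN})$ of $P_N\ltimes{\rm Sym}^2$.

In both cases induction in stages gives the assertion.
\end{proof}

\subsection{A Poincar\'e series}
Let $S_1$ be the union of $S$ and the real places. Every discrete series packet has a $\psi_U$-generic member, and this member embeds in $L^2(U\backslash G,\psi_U)$ \cite[Ch.\,15]{Wa}. Let $\pi_\infty$ be the contragredient of such a member. We choose the packet so that the family $\tau$ of \S\,\ref{sec:lift} has the required type. The gaps in its Harish-Chandra parameter are then at least $R/2$.

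Let $f_\infty$ be a diagonal matrix coefficient of $\pi_\infty$, formed with a vector that is finite under a maximal compact subgroup. The decay of such coefficients exceeds any given exponential rate once all the gaps are large enough \cite{Mi}. We fix $R$ so that $f_\infty(g)\|g\|^A$ is integrable.

Let $f$ be the product of $f_\infty$ and the characteristic functions of hyperspecial subgroups at $S$. By Lem.\,\ref{lem:gg}, $f$ acts on $(\omega\otimes I)_{S_1}$ by a nonzero operator. We claim that
\begin{equation}\label{eq:fE}
\int_{G(F_{S_1})}f(g)\,\vartheta(g)E(g)\,dg\neq0\qquad\text{for some }\vartheta,E .
\end{equation}

Suppose not. We may replace $E(g)$ by $E(yg)$ for any $y\in\tilde G(\A^{S_1})$. In case (2), shrink the support of the Schwartz function outside $S_1$ towards a point $x\in F^N$. By dominated convergence this replaces $\vartheta(g)$ by $(\omega(g)\Phi)(x)$, where $\Phi$ is the component at $S_1$.

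The resulting integral is continuous in $(x,y)$, and is left $\tilde G(F)$-invariant in $y$. By weak approximation it vanishes for all $x\in F_{S_1}^N$ and all $y\in\tilde G(\A)$. Take the constant term in $y$, and project to the cuspidal datum $\bigotimes\rho_i\mu^{-1}$. The Weyl conjugates of this datum are distinct, so this replaces $E$ by its defining section. Hence $f$ acts by zero on $(\omega\otimes I)_{S_1}$, a contradiction.

Let $K_1\subset G(\A^{S_1})$ be a compact open subgroup fixing $\vartheta E$. The series $\sum_{\gamma\in G(F)}(f\otimes1_{K_1})(\gamma g)$ is a cusp form, since $f_\infty$ is an integrable coefficient of a discrete series representation. Its integral against $\vartheta E$ unfolds to a positive multiple of \eqref{eq:fE}. So there is a cuspidal representation $\pi$, unramified at $S$ and with the chosen $\pi_\infty$, and a form $\varphi\in\pi$ with $\int_{G(F)\backslash G(\A)}\varphi\,\vartheta E\ne0$.

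\subsection{The central value}\label{sec:lift}
Replace $\rho$ by $\rho|\det|^s$ in this last integral. By \cite[Ch.\,10]{GRS} (see also \cite{JZ}), it vanishes identically unless $\pi$ is globally generic. For factorizable data and a large finite set $S'$, it then equals
\begin{equation}\label{eq:grs}
\frac{L^{S'}(s+\frac12,\pi\times\rho)}{L^{S'}(2s+1,\rho,r_0)}\prod_{u\in S'}Z_u(s).
\end{equation}
Here $r_0$ is an Asai representation in case (1), and ${\rm Sym}^2$ in case (2).

Being generic, $\pi$ has a functorial lift to $\GL_{2N-1}/K$ or $\GL_{2N+1}/F$. The lift is compatible with the local lifts, and is an isobaric sum of (conjugate) self-dual cuspidal representations \cite{CKPS,CPS}. Write it as $\tilde\pi^\vee$, so that $L^{S'}(s,\pi\times\rho)=L^{S'}(s,\tilde\pi^\vee\times\rho)$. The constituents of $\tilde\pi$ are regular algebraic up to twist, hence tempered everywhere by \cite[Thm.\,1.2]{Ca}. The local lift preserves Langlands exponents, so every $\pi_u$ is tempered.

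The exponents of $\rho_u$ are smaller in absolute value than some $b<\frac12$. Apply the Iwasawa decomposition and the usual gauge estimates for Whittaker functions. They bound the integrand of $Z_u(s)$, measure included, by
$$|\det x|^{\frac12+\Re(s)-b}\,\phi(x_1/x_2,\dots,x_{N-1}/x_N,x_N).$$
Here $x$ is the diagonal Iwasawa component in $\GL_N(K_{0,u})$, and $\phi$ is a Schwartz function. So $Z_u$ is holomorphic at $s=0$.

The denominator in \eqref{eq:grs} has no zero at $s=0$ \cite{Sh}. Hence $L^{S'}(\frac12,\tilde\pi^\vee\times\rho)\ne0$. Each factor $L^{S'}(s,\tilde\pi^\vee\times\rho_i\mu^{-1})$ is holomorphic at $\frac12$, so each is nonzero there.

Let $\tau$ be the family of cuspidal constituents of ${\rm AI}_{K_0/F}(\tilde\pi\mu)\ab^{w/2}$. It has the required type. It is fresh because $\pi$ is unramified at $S$. Its central values against $\mathcal P$ are nonzero, since local factors have no zeros. This proves Thm.\,\ref{thm:nv}. \qed

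\section{\bf A combinatorial lemma and its consequences}\label{sec:comb}

\subsection{Completing a diagram}
Finitely many nested pairs are {\it similar} if, at each $v$, their vertices can be placed in disjoint intervals so that each interval contains exactly one vertex of each pair. The vertices in one interval must have the same colour, and must be all endpoints or all points of one signature. We call the pairs {\it compatible} if they are similar and centred, possibly after adding one and the same point to all of them.

\begin{lemma}\label{lem:comb}
Let $(B_l,W_l)$ be compatible pairs. There are unions $A,A'$ of fresh families such that every $(B_l\sqcup A,W_l\sqcup A')$ is balanced and $\lambda(B_l,A')\,\lambda(A,W_l)\,\lambda(A,A')\neq0$.
\end{lemma}

\begin{proof}
Call a segment {\it far} if it contains everything drawn before it, with a margin at both ends that is large compared with all the weights used. We first add families from Thm.\,\ref{thm:nv}, each time taking for $\mathcal P$ all pieces present so far. If a point is to be added, use a family of kind (2) with that point and with far rows.

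At each $v$ the sequence of colours is now symmetric about the middle point. Call two consecutive vertices of the same colour a {\it defect}. Defects come in mirror pairs. Between the two vertices of a defect there is a number of the opposite colour, and by similarity it can be chosen independently of $l$. So each mirror pair is removed by inserting one segment of the opposite colour.

Do this for each mirror pair of the original diagrams, with the added point included. Complete the inserted segment to a row by far segments at the other places. Then add a family of kind (1) made of this row and of far rows.

All remaining defects lie in wide gaps. Choose a black weight and a white weight which give no central value, either against each other or against the weights used so far. These can be fixed before the margins. So each remaining mirror pair can be removed by a segment of one of these two weights. If the outermost segment is then white, add a black one around it.

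Suppose that this last step takes $p_v$ black and $p'_v$ white segments at $v$. At every place there is now exactly one more black vertex than white. So $p_v-p'_v$ is independent of $v$. Adding pairs of outer segments, white and then black, makes $p_v$ and $p'_v$ independent of $v$. These segments now form rows, which we realize by reference pieces.

The central factors in the product of the lemma are nonzero by construction. The other factors are nonzero by \S\,\ref{sec:crit}.
\end{proof}

\subsection{Cross ratios}
For the rest of this section, $X_1,X_2$ are pure families of the same type, and $Y_1,Y_2$ are pure families. We assume that the four pairs $(X_i,Y_j)$ are nested and separated, and that $\lambda(X_1,Y_2)\lambda(X_2,Y_1)\ne0$. We study the relation
\begin{equation}\label{eq:cr}
\lambda(X_1,Y_1)\,\lambda(X_2,Y_2)\ \sim\ \lambda(X_1,Y_2)\,\lambda(X_2,Y_1).
\end{equation}
It is essential for us that $Y_1$ and $Y_2$ may have different types.

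\begin{prop}\label{prop:ex}
Relation \eqref{eq:cr} holds in each of the following cases.
\begin{enumerate}
\item[(a)] The pairs $(X_i,Y_j)$ are compatible.
\item[(b)] The pairs $(X_i\sqcup Y_j\ab,\emptyset)$ are compatible, and $w(X_i)-w(Y_j)\ge2$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Apply Lem.\,\ref{lem:comb}, and then Thm.\,\ref{thm:pair} to the pairs $(X_i\sqcup A,Y_j\sqcup A')$. The sign $\varepsilon$ is the same for all four. The factors $c$ and $t'$ depend only on $j$, and $t$ only on $i$, so they cancel in the cross ratio. The $L$-values involving $A$ or $A'$ cancel as well. The theorem also shows that the conjugate of the denominator is nonzero.

(b) Lem.\,\ref{lem:comb} gives balanced pairs $(\Pi_{ij},A')$ with $\Pi_{ij}=X_i\sqcup Y_j\ab\sqcup A$. The four numbers $\lambda(\Pi_{ij},A')$ are nonzero, and their cross ratio is $1$. By Thm.\,\ref{thm:pair}, the cross ratio of the $t(\Pi_{ij},\varepsilon)$ is $1$.

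Now apply Lem.\,\ref{lem:t}, taking as blocks $X_i$, $Y_j\ab$ and the pieces of $A$. Place $X_i$ before $Y_j\ab$, and in a fixed position relative to $A$. Every factor then depends on only one of $i,j$, except for $[L(1,X_i\times(Y_j\ab)^\vee)]=[\lambda(X_i,Y_j)]$.
\end{proof}

The next proposition is a form of Chen's cross-ratio formula \cite{Ch}. We need it without his hypotheses on the field, the parity and the weights.

\begin{prop}\label{prop:same}
Relation \eqref{eq:cr} holds if $Y_1$ and $Y_2$ have the same type and the pairs are not exceptional.
\end{prop}

\begin{proof}
If exactly one rank is odd, the pairs are centred and Prop.\,\ref{prop:ex}(a) applies. It also applies if both ranks are even and $k=1$: add the common midpoint of all the segments.

Let both ranks be odd and $k\in\{0,2\}$, so that the two points are adjacent. Suppose that $X_i$ has no segment of length $2$. Add a black point next to the white one, on its other side, with the signature that nestedness requires. It lies strictly inside all segments, so (a) applies. If instead $Y_j$ has no segment of length $2$, add a white point next to the black one.

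In the remaining cases we may assume $k\geq2$, by \eqref{eq:fe}. Moving the diagram of $Y_j$ by a further $\frac12$ brings its midpoint closer to that of $X_i$. So $(X_i\sqcup Y_j\ab,\emptyset)$ is nested unless two points collide.

If both ranks are odd then $k\ge4$. The two points are distinct and have opposite signatures. Add a white point between them and use (b).

If both ranks are even, (K1) reduces us to $k\in\{2,3\}$. For $k=2$ add the common midpoint. For $k=3$ the two midpoints differ by $\frac12$, and we add the one which is not an integer. It lies strictly inside all segments, because a segment with integral midpoint has length at least $2$. Again (b) applies.
\end{proof}

Taking $X_1=X_2$ and $Y_1=Y_2$, we see that the nonvanishing of $\lambda(X,Y)$ is invariant under conjugation.

\subsection{Twisting one member}
Let $\eta=\chi\ab^j$ be unramified at $S$, and put
$$\varrho(X,Y)=\lambda(X,Y\eta^{-1})/\lambda(X,Y).$$
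Call a pure family $Y$ {\it sparse} if it consists of one row or one point, its {\it core}, and possibly of further rows. The endpoints of the further rows must be far from each other, from the core and from the diagram of $X_i$, at distances much larger than $|j|$.

\begin{lemma}\label{lem:move}
Let $Y$ be sparse, with $(X_i,Y)$ and $(X_i,Y\eta^{-1})$ nested and separated, and with all four values nonzero. If $Y$ has odd rank, suppose that $\eta$ has trivial signature. Then $\varrho(X_1,Y)\sim\varrho(X_2,Y)$ in each of the following cases: {\rm(i)} $j=0$; {\rm(ii)} $X_i$ or $Y$ has odd rank; {\rm(iii)} $Y$ has rank $2$ and none of the values is central.
\end{lemma}

\begin{proof}
Case (i) is Prop.\,\ref{prop:same}.

In case (ii), the twist translates the white diagram. It is nested before and after, so each white vertex stays in the same gap of the black diagram. For a white point against a black point this uses the condition on the signature. Different white vertices move in disjoint intervals, because $Y$ is sparse and the two ends of a core row are separated by the black point. If both ranks are odd, add a white point next to the black point, on the side away from the point of $Y$. The pairs are compatible, and Prop.\,\ref{prop:ex}(a) applies.

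In case (iii) we may assume that $X_i$ has even rank. Put $R(Y)=\lambda(X_1,Y)/\lambda(X_2,Y)$. By (i) and (K1), $R$ is unchanged, up to $\sim$, by a twist of finite order and by a step between $k$ and $k+2$ that avoids $k=1$. It remains to cross the centre, where the values may vanish.

So let $Y$ have $k=3$ and row $[b,a]$, so that $Y\ab^2$ has $k=-1$. Let $h$ be a reference piece with row $[b,a+1]$; it has $k=2$. The family $X_i$ has no vertex in $[a+\frac12,a+\frac52]$ or in $[b+\frac12,b+\frac52]$. Hence the pairs $(X_i\sqcup Y\ab,\emptyset)$ and $(X_i\sqcup h\ab,\emptyset)$ are compatible, with the point used above for $k=3$. Prop.\,\ref{prop:ex}(b) gives $R(Y)\sim R(h)$.

The same argument, after \eqref{eq:fe}, gives $R(Y\ab^2)\sim R(h\ab)$. Finally $R(h)\sim R(h\ab)$ by (K1), since these have $k=2$ and $k=0$.
\end{proof}

\section{\bf $L$-functions}\label{sec:L}

\subsection{Relative periods in odd rank}
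Let $\sigma$ be a piece of odd rank $n$ and weight $w$. Let $\omega_0$ be the quadratic character of $F(i)/F$, and put $\nu_\sigma=\omega_\sigma\ab^{-(n-1)w/2}\omega_0^{(n+1)/2}$. Then $\sigma\nu_\sigma^{-1}$ has weight $0$, and its point is the sign character at every $v$. So $s=0$ and $s=1$ are critical for it, and the values there are nonzero. Define
$$\Omega(\sigma)=\frac{\delta(\nu_\sigma)}{(2\pi i)^{d(n+1)/2}}\cdot\frac{L(1,\sigma\nu_\sigma^{-1})}{L(0,\sigma\nu_\sigma^{-1})}\in\C^\times .$$
For a piece $\mu$ of rank one, the functional equation of $L(s,\omega_0)$ gives $\Omega(\mu)\sim\delta(\mu)\sqrt{D_F}$.

\subsection{The main result on $L$-values}
Recall the exponent $e(m)$ from the introduction.

\begin{thm}\label{thm:main}
Let $F$ be totally real. Let $\sigma,\sigma'$ be pieces of any ranks $n,n'$ which do not form an exceptional pair, and let $\chi$ be a Hecke character of finite order. Let $m$ be critical for $L(s,\sigma\times\sigma')$, and let $m'$ be critical for $L(s,\sigma\times\sigma'\otimes\chi)$. If $m$ is the centre, assume $L(m,\sigma\times\sigma')\neq0$.
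\begin{enumerate}
\item If $\chi_v={\rm sgn}^{m'-m}$ for all real $v$, then
$$L(m',\sigma\times\sigma'\otimes\chi)\ \sim\ \bigl((2\pi i)^{d(m'-m)}\cG(\chi)\bigr)^{e(m)}\,L(m,\sigma\times\sigma').$$
\item If $n$ and $n'$ are even, the same holds when $\chi_v={\rm sgn}^{m'-m+1}$ for all real $v$.
\item If $n$ and $n'$ are odd, $\chi=1$, and $m<m'$ lie on opposite sides of the centre, then
$$L(m',\sigma\times\sigma')\ \sim\ (2\pi i)^{d(m'e(m')-me(m))}\sqrt{D_F}\ \Omega(\sigma)\,\Omega(\sigma')\,L(m,\sigma\times\sigma').$$
\end{enumerate}
In each case the quotient of the two sides lies in $\Q(\sigma,\sigma',\chi)$ and is ${\rm Aut}(\C)$-equivariant.
\end{thm}

\subsection{Proof of (1) and (2)}

\subsubsection{\bf Preparations}
By symmetry and (K2) we may assume $n\geq n'$ and $n>1$. Put $X=\sigma$, $Y=\sigma'^\vee\ab^{-m}$, $j=m'-m$ and $\eta=\chi\ab^j$. Then $\varrho(X,Y)$ is the ratio to be computed.

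Choose $S$, among the places where all the data are unramified, so that $(X,Y)$ and $(X,Y\eta^{-1})$ are separated. If $n>n'$, any place will do. If $n=n'$, nestedness shows that $Y$ is not a twist of $X$. Only one power of $\ab$ is permitted by the weights, so strong multiplicity one provides $S$.

If $\lambda(X,Y\eta^{-1})=0$ then its conjugates vanish too, and there is nothing more to prove. So assume it is nonzero.

For any pair of families with both values critical and nonzero, put
$$D(X,Y)=[\varrho(X,Y)\,\delta(\eta)^{-e}],$$
where $e$ counts the pairs (black vertex $>$ white vertex) at one place. For the given pair $e=e(m)$. The symbol $D$ is multiplicative in each variable and invariant under the swap. We prove that $D(X,Y)=1$ for all pure, separated, nonexceptional pairs. In case (2) all families below have even rank.

\subsubsection{\bf Reference families}\label{sec:ref}
Let $X_0$ and $Y_0$ be reference families, made from $K$ and $K'$ respectively. We claim that $D(X_0,Y_0)=1$ whenever it is defined. For pairs of pieces involving a character this is (K2).

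For two pieces of rank two, the $L$-function is a Hecke $L$-function of $KK'$. So it is the $L$-function of a piece of rank two over the maximal totally real subfield $F'$ of $KK'$, which is quadratic over $F$. Apply (K2) over $F'$, and note that $\delta(\eta\circ N_{F'/F})\sim\delta(\eta)^2$. In case (2), first multiply $\eta$ by the quadratic character of $K/F$. This changes neither the $L$-value nor the class of $\delta(\eta)^2$.

\subsubsection{\bf Neither value is central}\label{sec:nc}
Let $X_0,Y_0$ be reference families of the types of $X,Y$. Prop.\,\ref{prop:same}, applied at both critical points, gives
$$D(X,Y)\,D(X_0,Y_0)=D(X,Y_0)\,D(X_0,Y).$$
Lem.\,\ref{lem:move}, applied to each piece of $Y_0$, gives $D(X,Y_0)=D(X_0,Y_0)$. After the swap it gives $D(X_0,Y)=D(X_0,Y_0)$. Hence $D(X,Y)=1$.

\subsubsection{\bf One value is central, both ranks are even, and $j\neq0$}\label{sec:ee}
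The point to the right of the centre is then critical. By (K1) we may move the central value to that point, and \S\,\ref{sec:nc} applies. This uses both (1) and (2) in the noncentral case.

\subsubsection{\bf Reduction to sparse families}
In the remaining cases some value is central, so at least one rank is even. Reference families may now give vanishing values, and we use Thm.\,\ref{thm:nv} in their place.

For each row of $X$, and for its point, choose a sparse family of weight $w(X)$ with that core. Take all their further rows far apart, and let $X_*$ be the union of these families. If $N$ is large, the number of further rows is a sum of one or two large odd numbers. So these rows form the type of a union $\Phi$ of one or two further sparse families from Thm.\,\ref{thm:nv}. Thus $X\sqcup\Phi$ and $X_*$ are pure of the same type.

Then construct $Y_*$ and $\Phi'$ from $Y$ in the same way, with rows farther out. At each step include in $\mathcal P$ all earlier pieces and their twists by $\eta^{\pm1}$. Prop.\,\ref{prop:same} gives
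$$D(X\sqcup\Phi,Y\sqcup\Phi')\,D(X_*,Y_*)=D(X\sqcup\Phi,Y_*)\,D(X_*,Y\sqcup\Phi').$$
Expand both sides. Up to the swap, every factor other than $D(X,Y)$ has the form $D(Z,\tau)$, with $Z$ pure and $\tau$ a sparse family chosen after $Z$. It suffices to show that $D(Z,\tau)=1$.

In doing so we may use finitely many auxiliary pieces that depend on $Z$ and on the core of $\tau$. We choose them before $\tau$, include them and their twists in $\mathcal P$, and keep the further rows of $\tau$ far from them.

Let $Z_0$ be a reference family of the type of $Z$, made from $K$ and chosen in this way. Unless \S\,\ref{sec:ee} already applies, Lem.\,\ref{lem:move}(i),(ii) gives $D(Z,\tau)=D(Z_0,\tau)$. We are reduced to $D(f,\tau)$, where $f$ is a reference piece.

\subsubsection{\bf The case $j\ne0$}
By \S\,\ref{sec:ee} we may assume that $f$ or $\tau$ has odd rank. Let $\tau_0$ be a reference family of the type of $\tau$, made from $K'$. Only one of the two values for $(f,\tau_0)$ is central. By (K3) we can make it nonzero by twisting each piece of $\tau_0$. For two pieces of rank two, apply (K3) to the base change of $f$ to $K'$, which is cuspidal.

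The piece $f$ is sparse. So Lem.\,\ref{lem:move}(ii), after the swap, gives $D(f,\tau)=D(f,\tau_0)$. This is $1$ by \S\,\ref{sec:ref}.

\subsubsection{\bf The case $j=0$}
Now twisting by $\eta$ preserves types. Apply Prop.\,\ref{prop:ex}(a) with $X_1=X\eta$ and $X_2=X$. It shows that $D(X,Y_1)=D(X,Y_2)$ whenever the two pairs are compatible and both symbols are defined. By the swap, the same holds in the first variable. We use this to move away from the centre.

If $f$ is a character, raise the upper endpoint of every segment of $\tau$ by $1$, and realize the new type by a reference family. If $\tau$ has odd rank, do the same to $f$. In both cases the new pair is compatible with $(f,\tau)$ and is not central. So $D(f,\tau)=1$ by \S\,\ref{sec:nc}.

If both ranks are even, first make room. At the places where the segment of $f$ contains the core of $\tau$, lengthen it by $1$ at both ends. Let $f'$ be a reference piece with this row, chosen before $\tau$. Let $\tau_0$ be a reference family whose type is obtained by raising all upper endpoints of $\tau$ by $1$. After adding the common midpoint of $(f,\tau)$, we see that $(f,\tau)$ is compatible with $(f',\tau)$, and $(f',\tau)$ with $(f',\tau_0)$. Hence
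$$D(f,\tau)=D(f',\tau)=D(f',\tau_0)=1 .$$
This completes the proof of (1) and (2). \qed

\subsection{Proof of (3)}
Put $Q(X,X')=L(m',X\times X')/L(m,X\times X')$. First let $\sigma'=\mu'$ have rank one. Part (1) compares $L(m',\sigma\mu')$ with $L(1,\sigma\nu_\sigma^{-1})$, and $L(m,\sigma\mu')$ with $L(0,\sigma\nu_\sigma^{-1})$. It gives
$$Q(\sigma,\mu')\ \sim\ \frac{\delta(\nu_\sigma\mu'\ab^{m'-1})^{(n+1)/2}}{\delta(\nu_\sigma\mu'\ab^{m})^{(n-1)/2}}\cdot\frac{L(1,\sigma\nu_\sigma^{-1})}{L(0,\sigma\nu_\sigma^{-1})}\ \sim\ (2\pi i)^{d\left(m'\frac{n+1}2-m\frac{n-1}2\right)}\delta(\mu')\,\Omega(\sigma).$$
This is (3) for $n'=1$.

In general choose $S$ as above. Take reference families $\sigma_0=\Phi\sqcup\mu$ and $\sigma_0'=\Phi'\sqcup\mu'$ of the types of $\sigma$ and $\sigma'$, where $\mu,\mu'$ are the characters. No value is central. Prop.\,\ref{prop:same} gives
$$Q(\sigma,\sigma')\,Q(\sigma_0,\sigma_0')\sim Q(\sigma,\sigma_0')\,Q(\sigma_0,\sigma').$$
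Lem.\,\ref{lem:move}(ii), applied to the pieces of rank two, gives $Q(\sigma,\Phi')\sim Q(\sigma_0,\Phi')$ and $Q(\Phi,\sigma')\sim Q(\Phi,\sigma_0')$. Therefore
$$Q(\sigma,\sigma')\ \sim\ \frac{Q(\sigma,\mu')\,Q(\mu,\sigma')}{Q(\mu,\mu')}\ Q(\Phi,\Phi').$$
The three terms of the fraction were computed above. Since $m'-m$ is odd, part (2) gives $Q(\Phi,\Phi')\sim(2\pi i)^{d(m'-m)(n-1)(n'-1)/2}$. The periods of $\mu$ and $\mu'$ cancel, leaving $\sqrt{D_F}\,\Omega(\sigma)\Omega(\sigma')$. The exponents of $(2\pi i)^d$ add up to $m'(nn'+1)/2-m(nn'-1)/2$. This proves (3). \qed

\subsection{An example with modular forms}
Let $f$ and $g$ be the newforms of level one and weights $26$ and $12$. Their adjoint lifts $\sigma,\sigma'$ to $\GL_3/\Q$ are pieces of weight $0$ with rationality field $\Q$. Their segments are $[-25,25]$ and $[-11,11]$, and both points are sign characters. The critical points of the degree nine $L$-function $L(s,\sigma\times\sigma')$ are $2,4,\dots,10$ and $-1,-3,\dots,-9$, and no two of them are consecutive. Thm.\,\ref{thm:main} shows that the five numbers
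$$\pi^{-5m}L(m,\sigma\times\sigma'),\qquad m=2,4,6,8,10,$$
are rational multiples of one another.

\end{document}
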